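# Periodic stripes are the ground states of the dipolar Ising model

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider the Ising model on $\mathbb Z^d$ with nearest-neighbour ferromagnetic coupling $J$ and antiferromagnetic interaction $|x-y|^{-p}$. For every $d\ge2$ and every positive $p\ge d-2$, we prove that the ground states are periodic stripes as soon as the optimal stripe width exceeds a constant depending only on $d$. The case $d=2$, $p=3$ is the stripe conjecture for the dipolar Ising model at large $J$. The case $d=3$, $p=1$ is the Coulomb-frustrated ferromagnet. Exact results on the lattice were previously known only for $p\ge d+2$.

## 1. Introduction

Let $d\ge 2$ and $\Lambda=(\mathbb Z/L\mathbb Z)^d$. We identify $\sigma\in\{\pm1\}^\Lambda$ with its periodic extension. A nearest-neighbour bond is *broken* if its two spins differ, and $b(\sigma)$ is the number of broken bonds. Up to a constant, the energy is

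$$H(\sigma)=2J\,b(\sigma)+\tfrac12Q(\sigma),\qquad Q(\sigma)=\sum_{x\in\Lambda}\ \sum_{\zeta\in\mathbb Z^d\setminus 0}\frac{\sigma_x\sigma_{x+\zeta}}{|\zeta|^p}.$$

We allow all $p>0$ with $p\ge d-2$. For $p\le d$ the sum is taken in the Ewald sense (2.2), and it is finite exactly when $\sum_x\sigma_x=0$.

A *stripe state of width $h$* is a translate of $(-1)^{\lfloor x_i/h\rfloor}$ for some $i$. Let $\mathcal E(h)$ be its energy per site. As shown in §2, there are numbers

$$J_1<J_2<\dots\uparrow J_c:=\tfrac12\sum_{\zeta\ne0}|\zeta_1||\zeta|^{-p}$$

such that the set $\mathcal W(J)$ of minimizers of $\mathcal E$ is $\{h\}$ for $J_{h-1}<J<J_h$ and $\{h,h+1\}$ for $J=J_h$. Note that $J_c=\infty$ when $p\le d+1$. Put $\mathcal E_*=\min\mathcal E$.

### Previous results

The central case is $d=2$, $p=3$, which models a thin magnetic film. Computations of MacIsaac et al. [MWRD] led to the conjecture that for large $J$ the minimizers on commensurate tori are exactly the optimal stripes. It is stated precisely, as an open problem, in [FG, §1]. Lamellar ground states are also predicted for $d=3$, $p=1$ [GTV]. To my knowledge, the best rigorous results are the following.

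* For the dipolar model, Giuliani, Lebowitz and Lieb [GLL] proved that stripes are optimal among one-dimensional configurations. They also gave a general lower bound of the right order, with a non-sharp constant. Fermi and Giuliani [FG] proved optimality among configurations whose domain walls are complete straight lines.
* Among all configurations, with $J$ close to $J_c<\infty$, optimality was proved by Giuliani and Seiringer [GS] for $p>2d$ and by Daneri and Runa [DR1] for $p\ge d+2$. The latter name $p=d+1$, $p=d$ and $p=d-2$ as the physical exponents one would like to reach.
* For continuum analogues, stripes are known for $p$ slightly below $d+2$ with anisotropic energies [K], and for $p\ge d+3$ with isotropic ones [DR2]. Recently Reggiani [R] proved that lamellae minimize the continuum Ohta–Kawasaki and Yukawa energies for $2\le d\le7$.

The bound in [R] does not settle the lattice problem. The lattice kernel is different, and a continuum bound is attained only at the optimal real width, which is generically not an integer.

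### New results

For a set $\mathcal W$ of widths, let $\mathcal N_{R,\mathcal W}(\sigma)$ count the *defective* sites $x\in\Lambda$: those for which $\sigma$ restricted to $x+[-R,R]^d$ agrees with no stripe state of width in $\mathcal W$.

**Theorem 1.** *For each $d\ge2$ there is $h_0=h_0(d)$ with the following property. Let $p>0$, $p\ge d-2$ and $J_{h_0}<J<J_c$. For every $R$ there is $c>0$ such that, for all $L$ and all $\sigma$,*

$$H(\sigma)\ \ge\ \mathcal E_*|\Lambda|+c\,\mathcal N_{R,\mathcal W(J)}(\sigma).$$

*Consequently:*

1. *If $L$ is a multiple of $2h$ for some $h\in\mathcal W(J)$, the minimizers of $H$ are exactly the $L$-periodic stripe states with width in $\mathcal W(J)$.*
2. *If $p>d$, then $\min H/|\Lambda|\to\mathcal E_*$ as $L\to\infty$ through all integers, and the fraction of defective sites in any minimizer tends to $0$.*
3. *If $p>d$, flipping a nonempty finite set of spins in an optimal stripe state on $\mathbb Z^d$ strictly increases the energy.*

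This proves the conjecture in [FG]. It also covers, for the lattice functional of [DR1], all three physical exponents. We do not compute $h_0$, and we make no claim about narrow stripes.

Theorem 1 follows from a universal optimality property, in the spirit of [CK]. For $m>0$ let

$$Y_m(x)=\int_0^\infty(4\pi t)^{-d/2}e^{-|x|^2/4t-m^2t}\,dt$$

be the Yukawa potential on $\mathbb R^d$. Define $Q_m$ like $Q$, with $Y_m(\zeta)$ in place of $|\zeta|^{-p}$. For an energy $F$, let $\bar F(\ell)$ be its value per broken bond on stripes of width $\ell$. Given $h$, set

$$b_h=(h+1)b(\sigma)-|\Lambda|,\qquad b_{h+1}=|\Lambda|-h\,b(\sigma),$$

$$X[F]=F(\sigma)-b_h\bar F(h)-b_{h+1}\bar F(h+1).$$

Thus $X[F]$ is the excess of $F$ over a formal mixture of stripes of widths $h$ and $h+1$ with the same volume and perimeter as $\sigma$. It is linear in $F$, and it vanishes for $F=b$ and $F=|\Lambda|$.

**Theorem 2.** *If $h\ge h_0(d)$, then for every $m>0$ and every $R$,*

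$$X[Q_m]\ge c\,\mathcal N_{R,\{h,h+1\}}(\sigma)\qquad\text{for all }L,\sigma.$$

*The constant $c=c(d,h,R,m)>0$ can be chosen uniformly for $m$ in bounded sets.*

When $mh$ is large we use slicing and the cross term of [GR, DR1] (§4). The main work is the regime of bounded $mh$ (§5). There we split the field energy into one-dimensional pieces and apply an exact discrete calibration (§3). We then recombine the pieces after a nonlinear change of the field variable. Splitting and recombining both use the identity

$$\sum_{i=1}^d(y_i-a)^2-(d-1)a^2=\Big(\sum_iy_i-a\Big)^2-\sum_{i\ne j}y_iy_j. \tag{1.1}$$

## 2. Reduction to Theorem 2

Write $D_\zeta f=f(\cdot+\zeta)-f$ and $\nabla_i=D_{e_i}$. The lattice Laplacian is $\Delta=\sum_i\Delta_i$, where $-\Delta_i$ has symbol $\lambda_i=2-2\cos k_i$ on $[-\pi,\pi]^d$. Put

$$\lambda=\sum_i\lambda_i,\qquad M=2\sinh\frac m2,\qquad \tau_m(\ell)=\tanh\frac{m\ell}2,\qquad w(m)=\frac2{mM^2}.$$

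A *corner* is a plaquette on which $\nabla_i\nabla_j\sigma\ne0$, where $i\neq j$. Let $N$ be the number of corners. Our inequalities are unchanged if $L$ is replaced by a multiple, and $\mathcal N_{R,\mathcal W}$ increases with $R$. So we may assume $L>10h$ and $R\ge2h+2$. We abbreviate $\mathcal N=\mathcal N_{R,\{h,h+1\}}$.

**Superposition.** The quadratic form $Q_m$ has symbol $\hat Y_m(k)=\sum_{\zeta\ne0}Y_m(\zeta)\prod_i\cos k_i\zeta_i$. Splitting the integral at $t=1$ and applying Poisson summation gives

$$\hat Y_m(k)=\sum_{\nu\in\mathbb Z^d}\frac{e^{-|k+2\pi\nu|^2-m^2}}{|k+2\pi\nu|^2+m^2}+\sum_{\zeta\ne0}e^{ik\cdot\zeta}\!\int_0^1\!\frac{e^{-|\zeta|^2/4t-m^2t}}{(4\pi t)^{d/2}}dt-\int_1^\infty\!\frac{e^{-m^2t}}{(4\pi t)^{d/2}}dt. \tag{2.1}$$

By scaling, $|x|^{-p}$ is a positive multiple of $\int_0^\infty Y_m(x)m^{p-d+1}dm$ if $p>d-2$, and of $Y_0(x)$ if $p=d-2>0$. Accordingly,

$$Q=c_{d,p}\int_0^\infty Q_m\,m^{p-d+1}dm\quad(p>d-2),\qquad Q=c_d\lim_{m\to0}Q_m\quad(p=d-2). \tag{2.2}$$

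For $p\le d$ this is the definition of $Q$. By (2.1), only the mode $k=0$ can then diverge, and it diverges to $+\infty$.

**Slices.** Define

$$\Pi f(k)=f(k)-\sum_if(k_ie_i)+(d-1)f(0),$$

$$U_m(\sigma)=\frac{\sinh m}m\sum_i\big\langle\sigma,\big((M^2-\Delta_i)^{-1}-M^{-2}\big)\sigma\big\rangle .$$

For $\nu\in\mathbb Z^{d-1}$ let $m_\nu=(m^2+4\pi^2|\nu|^2)^{1/2}$. Poisson summation gives $\sum_{\zeta'\in\mathbb Z^{d-1}}Y_m(s,\zeta')=\sum_\nu e^{-m_\nu|s|}/(2m_\nu)$ for $s\ne0$. Also $\sum_se^{-m|s|+ik_1s}=2\sinh m/(\lambda_1+M^2)$. Hence

$$Q_m=\hat Y_m(0)|\Lambda|+\sum_\nu U_{m_\nu}+V_m, \tag{2.3}$$

where $V_m$ is the form with symbol $\Pi\hat Y_m$. This symbol vanishes on the coordinate axes, so $V_m$ vanishes on stripes and $X[V_m]=V_m$.

**Stripe energies.** Let $\sigma$ have width $\ell$ and $v=(M^2-\Delta)^{-1}\sigma$. At distance $x$ from the middle of a stripe,

$$M^2\sigma v=1-\frac{\cosh mx}{\cosh(m\ell/2)\cosh(m/2)}.$$

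The sum of $\sigma v$ across one stripe is therefore

$$g(\ell):=M^{-2}\Big(\ell-\frac{2\tau_m(\ell)}{\sinh m}\Big),$$

and $\bar U_m(\ell)=-w(m)\tau_m(\ell)$.

Since $\mathcal E(\ell)=(4J+\bar Q(\ell))/2\ell$, we have

$$\mathcal E(h+1)-\mathcal E(h)=\frac{2(J_h-J)}{h(h+1)},\qquad 4J_h:=h\bar Q(h+1)-(h+1)\bar Q(h).$$

By (2.3), $4J_h$ is the superposition (2.2) of

$$\sum_\nu w(m_\nu)\big[(h+1)\tau_{m_\nu}(h)-h\tau_{m_\nu}(h+1)\big].$$

By concavity each bracket increases strictly to $1$ as $h\to\infty$. Moreover $\sum_\nu w(m_\nu)=2\sum_{\zeta\neq0}|\zeta_1|Y_m(\zeta)$. So $J_h$ increases strictly to $J_c$ when $p>d-2$. The same holds for $p=d-2$, since the term $\nu=0$ tends to $h(h+1)(2h+1)/12$ as $m\to0$.

**Proof of Theorem 1 from Theorem 2.** For $h\ge h_0$, (2.2) gives $X[H]\ge c\mathcal N$, that is,

$$H-\mathcal E_*|\Lambda|\ge c\mathcal N+\sum_{\ell\in\{h,h+1\}}\ell\,b_\ell\,(\mathcal E(\ell)-\mathcal E_*).$$

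If $\mathcal W(J)=\{h,h+1\}$, this is the claimed inequality.

If $\mathcal W(J)=\{h_*\}$, take $h=h_*$ when $|\Lambda|\ge h_*b$ and $h=h_*-1$ otherwise. Let $h'$ be the other element of $\{h,h+1\}$. Then $b_{h'}\ge0$, so $H-\mathcal E_*|\Lambda|\ge c(\mathcal N+b_{h'})$.

Let $a_\ell$ count the sites whose $R$-cube is striped with width $\ell$. Then $|\Lambda|=a_h+a_{h+1}+\mathcal N$. Grouping these sites into segments that cross one stripe gives $b=a_h/h+a_{h+1}/(h+1)+O(\mathcal N)$. Thus $a_{h'}=h'b_{h'}+O(\mathcal N)$, with constants depending on $d,h$. The inequality follows because $\mathcal N_{R,\{h_*\}}=\mathcal N+a_{h'}$.

Statement 1 follows since $R$ is arbitrary. For statement 2, truncate optimal stripes to a box; the kernel is summable, so this costs $o(|\Lambda|)$. For statement 3, fix $R$ so that the perturbed state has a defective site, repeat the perturbation with period $L\in2h_*\mathbb N$ for its optimal width $h_*$, and let $L\to\infty$. ∎

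## 3. An exact one-dimensional calibration

For $m>0$ and $n>0$ define

$$\mathcal L(P,P')=\frac{P^2+P'^2}2+\frac{(P'-P-1)^2}{M^2},\qquad \beta_n=\frac1{\sinh m\cosh(mn/2)},\qquad\kappa_n=\frac{\beta_n^2}{M^2},$$

$$\alpha_n=\kappa_nm\sinh m=M^{-2}-g'(n),\qquad\theta_n(P)=\frac1m\operatorname{arsinh}\frac P{\beta_n},$$

$$\omega_n(\theta)=2\alpha_n\cosh m\theta\,\big(\cosh\tfrac{mn}2-\cosh m\theta\big).$$

The function $\omega_n$ is nonnegative exactly on $[-n/2,n/2]$. Its integral over that interval is $ng'(n)-g(n)$.

**Lemma 3.** *Let $P_0,\dots,P_\ell\in\mathbb R$. Put $a_k=\theta_n(P_k)$, $z_k=a_k-a_{k-1}$ and $\rho_k=\max(|a_k|,|a_{k-1}|)$. Let $I=[a_0,a_\ell]$, empty if $a_0>a_\ell$. Then*

$$\sum_{k=1}^\ell\mathcal L(P_{k-1},P_k)\ge g(n)+(\ell-n)g'(n)+\sum_{k=1}^\ell\Big(\alpha_n+\frac{\kappa_nm^4}8\rho_k^2\Big)(z_k-1)^2+E,$$

*where $E=\int_{I\triangle[-n/2,n/2]}|\omega_n|$. In particular, $E=ng'(n)-g(n)$ if $P_0=P_\ell$.*

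*Proof.* Drop the index $n$. Consider one step from $a=\theta(P)$ to $a'=\theta(P')$, and put $z=a'-a$, $t=mz$, $y=m(a+a')$. Note that $y^2/4+t^2/12\ge m^2\rho^2/4$. The addition formulas give

$$\mathcal L(P,P')-g'(n)=\kappa\big[\cosh y\,(\cosh t\cosh m-1)+\cosh t-\cosh m\big]+\alpha-\int_a^{a'}\Omega, \tag{3.1}$$

where $\Omega(\theta)=2\alpha\cosh(mn/2)\cosh m\theta$.

*Case $z\ge0$.* We have $\int_a^{a'}(\Omega-\omega)=\kappa\sinh m\,(\cosh y\sinh t+t)$. Therefore

$$\mathcal L-g'(n)+\int_a^{a'}\omega=\kappa\big[(\cosh y-1)(\cosh(t-m)-1)+\Psi(t)\big],$$

where $\Psi(t)=\cosh(t-m)-1+\cosh t-\cosh m-(t-m)\sinh m$. The function $\Psi(t)-\frac{\sinh m}m(t-m)^2$ has double zeros at $0$ and $m$, and its fourth derivative is at least $2$. By the Hermite remainder formula it is at least $t^2(t-m)^2/12$. So the right side is at least $(\alpha+\kappa m^4\rho^2/4)(z-1)^2$.

*Case $z<0$.* Using $\frac{1+\cosh m}2\ge\frac{\sinh m}m+\frac{m^2}{12}$, the bracket in (3.1) satisfies

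$$(\cosh y-1)(\cosh t\cosh m-1)+(1+\cosh m)(\cosh t-1)\ \ge\ \frac{\sinh m}mt^2+\Big(\frac{y^2}4+\frac{t^2}{12}\Big)(t^2+m^2).$$

Also $\Omega-\omega_+\ge2\alpha$, where $\omega_+=\max(\omega,0)$. Hence

$$\mathcal L-g'(n)+\int_a^{a'}\omega_+\ \ge\ \alpha(z^2+1+2|z|)+\frac{\kappa m^4\rho^2}4(z^2+1)\ \ge\ \Big(\alpha+\frac{\kappa m^4\rho^2}8\Big)(z-1)^2.$$

Now sum over the steps. The increasing steps cover $I$, so the integrals on the left add up to at most $\int_I\omega=ng'(n)-g(n)-E$. ∎

**Blocks.** An *$i$-block* is a run $B=\{x_1,\dots,x_\ell\}$ of equal spins between consecutive broken bonds on a line in direction $e_i$. There are $b(\sigma)$ blocks in total. A line of $\Lambda$ without broken bonds is a *ring*, and has $\ell=L$.

Given $v:\Lambda\to\mathbb R$ and a block or ring $B$ with spin $\sigma_B$, put $x_0=x_1-e_i$ and

$$P_k=-\sigma_B\nabla_iv(x_k)\quad(0\le k\le \ell),\qquad \mathcal L(B)=\sum_{k=1}^\ell\mathcal L(P_{k-1},P_k).$$

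Note that $P_k-P_{k-1}=-\sigma\Delta_iv(x_k)$.

## 4. The regime of large $mh$

In this section constants depend only on $d$ unless stated otherwise. Put

$$N_{ij}(s,t)=\#\{x:D_{se_i}D_{te_j}\sigma(x)\ne0\},\qquad N_r=r^{-2}\sum_{i<j}\sum_{s,t=1}^rN_{ij}(s,t).$$

The function $N_{ij}$ is even and subadditive in each variable. For such a function $\phi\geq0$ with $\phi(0)=0$, averaging $\phi(s)\le\phi(a)+\phi(s-a)$ gives $\phi(s)\le\frac3r\sum_{a=1}^r\phi(a)$ for $1\le s\le r$. Thus

$$N_{ij}(s,t)\le9\lceil s/r\rceil\lceil t/r\rceil N_r\quad(s,t\ge1),\qquad\text{and in particular}\quad N=N_1\le9N_r. \tag{4.1}$$

**Lemma 4.** *There is $K_1$ such that, if $h\ge5$, $mh\ge K_1$ and $r=\lceil1/m\rceil$, then*

$$X[U_m]\ge-Cm^{-2}e^{-3mh/4}N_r. \tag{4.2}$$

*If also $m\ge1$, then $X[U_m]\ge c'\mathcal N-C'N$. Here $c',C'>0$ depend on $d,h,R$ and, locally uniformly, on $m$.*

*Proof.* For $v=(M^2-\Delta_i)^{-1}\sigma$, the quantity $\langle\sigma,v\rangle=\|\nabla_iv\|^2+M^2\|v\|^2$ is the sum of $\mathcal L(B)$ over the blocks and rings in direction $i$. A ring contributes $L/M^2$. For a block, Lemma 3 with $n=\ell$ gives $\mathcal L(B)\ge g(\ell)+E_B$; without $E_B$ this is the one-dimensional bound of [GLL]. Writing $\tau=\tau_m$ and $\delta=\tau(h+1)-\tau(h)$, we obtain

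$$X[U_m]\ge w(m)\,\delta\Big(|\Lambda|-\sum_{\text{blocks}}\varphi(\ell_B)\Big)+\sum_{\text{blocks}}E_B,\qquad\varphi(\ell)=h+\frac{\tau(\ell)-\tau(h)}\delta. \tag{4.3}$$

We have $\frac12(1-e^{-m})(1-\tau(h))\le\delta\le2me^{-mh}$. For large $K_1$ the function $\varphi$ therefore has three properties.

* By concavity, $\varphi(\ell)\le\ell$, with equality only for $\ell\in\{h,h+1\}$.
* For all $\ell$, $\varphi(\ell)\le h+4\max(1,1/m)<2h$.
* For $\ell<r$ we have $\tau(\ell)<1/2$, and so $\varphi(\ell)\le-2h$.

Consider the $i$-blocks such that both the block and its predecessor on the line have length at least $r$. Let $W_i$ consist of the first $\min(\ell,2h)$ sites of each such block. A block shorter than $r$ cancels the contribution of its successor, so

$$\sum_B\varphi(\ell_B)\le\sum_i|W_i|\le\Big|\bigcup_iW_i\Big|+\sum_{i<j}|W_i\cap W_j|. \tag{4.4}$$

Let $u_i$ be the indicator of $\{D_{re_i}\sigma\ne0\}$. If $x\in W_i$, then $\sum_{s=1}^{3h}u_i(x-se_i)\ge r$. If $u_iu_j=1$ at a site, then $D_{re_i}D_{re_j}\sigma\ne0$ there. Hence

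$$r^2|W_i\cap W_j|\le\sum_{s,t=1}^{3h}\sum_yu_i(y+te_j)\,u_j(y+se_i)\le\sum_{s,t=1}^{3h}\big(N_{ij}(r,r)+N_{ij}(r,t)+N_{ij}(s,r)\big).$$

By (4.1), $|W_i\cap W_j|\le C(mh)^3N_r$. Since $w(m)\delta\le4m^{-2}e^{-mh}$, this proves (4.2).

Now let $m\ge1$, so that $r=1$. In (4.3)–(4.4) we gain a fixed positive amount for each site outside $\bigcup_iW_i$ and for each block of length outside $\{h,h+1\}$. We also gain for each pair of consecutive blocks of lengths $h$ and $h+1$. Indeed, small $E_B$ forces $|P_0|$ and $|P_\ell|$ to be close to $\tau(\ell)/\sinh m$, and consecutive blocks share one of these values.

Suppose that within distance $R+5h$ of $x$ there is no corner, no site outside $\bigcup_iW_i$, and no end of one of the blocks just listed. In that cube $\sigma$ is a sum of functions of single coordinates. Being two-valued, it depends on only one coordinate. Since $x$ lies in some $W_i$, that coordinate is $x_i$, and the blocks near $x$ have a common length in $\{h,h+1\}$. So $x$ is not defective, which proves the second claim. ∎

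Put $m'=(m^2+4\pi^2)^{1/2}$. It is one of the masses $m_\nu$.

**Proposition 5.** *There is $K_0=K_0(d)$ such that, for $h$ large and $mh\ge K_0$,*

$$X[Q_m]\ge cm^{-2}e^{-Cm}N+\max(0,X[U_{m'}]).$$

*Proof.* For $c_1,\dots,c_d\in[-1,1]$ and $i\ne j$, repeated use of $1-ab=(1-a)+(1-b)-(1-a)(1-b)$ gives

$$\prod_lc_l-1+\sum_l(1-c_l)\ge(1-c_i)(1-c_j).$$

Take $c_l=\cos k_l\zeta_l$. By Plancherel's theorem,

$$V_m\ge\tfrac14\sum_{\zeta\neq0}Y_m(\zeta)\|D_{\zeta_ie_i}D_{\zeta_je_j}\sigma\|^2\ge\sum_{\zeta\neq0}Y_m(\zeta)N_{ij}(\zeta_i,\zeta_j).$$

For $\zeta\in[1,r]^d$, the scaling $Y_m(x)=m^{d-2}Y_1(mx)$ gives $r^dY_m(\zeta)\ge cm^{-2}e^{-Cm}$. Hence $V_m\ge cm^{-2}e^{-Cm}N_r$.

By (4.1) and (4.2), the negative parts of the terms $X[U_{m_\nu}]$ add up to at most $Cm^{-2}e^{-mh/2}N_r$. For $h$ and $mh$ large, this is at most half of the lower bound on $V_m$. Now use (2.3) and $N\le 9N_r$. ∎

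## 5. The regime $mh\le K_0$

Fix $K_0$ as in Proposition 5. Throughout this section $0<m\le K_0/h$ and $h$ is large. Constants depend only on $d$ and on any indicated subscripts. Put

$$v=(M^2-\Delta)^{-1}\sigma,\qquad G=\langle\sigma,v\rangle,\qquad\mathcal D=\sum_{i<j}\|\nabla_i\nabla_jv\|^2.$$

**Proposition 6.** $X[G]\ge ch^3N+h\mathcal D$.

### 5.1 Splitting the energy

Let $\alpha=\alpha_{h+1}$ and $\alpha_*=M^{-2}-g(h+1)+g(h)$. For $n\in[h,h+1]$ the definitions give $c\le\alpha_nm^2\le1$, $\kappa_nm^4\ge c$ and $0\le-\partial_n\alpha_n\le n/2$. Consequently

$$ch^2\le\alpha\le\alpha_*\le\alpha_h\le\alpha+h.$$

Put $A_i=-\sigma\Delta_iv$. Then $M^2\sigma v=1-\sum_iA_i$, so

$$G=\sum_i\|\nabla_iv\|^2+M^{-2}\sum_x\Big(\sum_iA_i-1\Big)^2.$$

Apply (1.1) and the identity $\sum_xA_iA_j=\|\nabla_i\nabla_jv\|^2$. Summing over all blocks and rings, we get

$$G=\sum_B\mathcal L(B)+2M^{-2}\mathcal D-(d-1)M^{-2}|\Lambda|.$$

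Define

$$T(B)=\begin{cases}\mathcal L(B)-g(h)-(\ell-h)(M^{-2}-\alpha_*)&\text{for a block},\\ \mathcal L(B)-\ell(M^{-2}-\alpha_*)&\text{for a ring}.\end{cases}$$

Since $\bar G=g$,

$$X[G]=\sum_BT(B)+2M^{-2}\mathcal D-(d-1)\alpha_*|\Lambda|. \tag{5.1}$$

For $n\in\{h,h+1\}$ we have $|\omega_n(\theta)|\ge ch\big||\theta|-n/2\big|$. Let $\mu$ be the measure of $I\triangle[-n/2,n/2]$ in Lemma 3. Then $E\ge ch\mu^2$, and every block satisfies

$$T(B)\ge(\ell-n)(\alpha_*-\alpha_n)+\sum_k(\alpha_n+c\rho_k^2)(z_k-1)^2+ch\mu^2. \tag{5.2}$$

For a ring the same holds with $\ell$ in place of $\ell-n$ and without the last term. We also record that

$$a_\ell-a_0\le n+\mu,\qquad\text{and}\qquad \mu=|a_0+\tfrac n2|+|a_\ell-\tfrac n2|\ \text{ if }\mu<n. \tag{5.3}$$

### 5.2 A common variable for both widths

We use the calibration $n=h$ on short blocks and $n=h+1$ on all others. To recombine them, we express both in the variable $\theta=\theta_{h+1}$. Put

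$$\vartheta_i=\theta(\nabla_iv),\qquad z_i(x)=-\sigma_x\big(\vartheta_i(x)-\vartheta_i(x-e_i)\big),\qquad\rho_i(x)=\max\big(|\vartheta_i(x)|,|\vartheta_i(x-e_i)|\big).$$

Along a block or ring in direction $i$, these are the quantities of Lemma 3 for $n=h+1$. Call a block *good* if $\theta(P_0)\le-h/4$ and $\theta(P_\ell)\ge h/4$, and *bad* otherwise.

Let $\Xi=\theta\circ\theta_h^{-1}$ and $q=\beta_h/\beta_{h+1}=(\alpha_h/\alpha)^{1/2}$. Then $\Xi'(a)=q\big(1+(q^2-1)\tanh^2ma\big)^{-1/2}$, so

$$1\le\Xi'\le q\le1+Chm^2,\qquad|\Xi''|\le Cm^2. \tag{5.4}$$

For a constant $K\ge1$ chosen below, put $\Gamma=Kh$ and $\gamma=(\alpha-\Gamma)^{1/2}$. For large $h$ we have $c\le\gamma m\le1$. If $x$ is the $k$-th site of an $i$-block of length $\ell$ and $k\le3h$, put

$$\psi_i(x)=\sqrt{\alpha_*}-\gamma z_k^*,\qquad z_k^*=\begin{cases}\Xi(k-\frac h2)-\Xi(k-1-\frac h2),&\ell\le h,\\1,&\ell>h.\end{cases}$$

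At all other sites put $\psi_i=0$. Then

$$|\sqrt{\alpha_*}-\gamma|+|\psi_i|\le C_Kmh. \tag{5.5}$$

Finally, set $y_i=\gamma z_i+\psi_i$. We write $\langle t\rangle=t^2\mathbf 1_{|t|>1/4}$, so that $|t|\le\frac14+4\langle t\rangle$.

**Lemma 7.** *For a suitable $K=K(d)$, every block or ring $B$ in direction $i$ satisfies*

$$T(B)\ge\sum_{x\in B}\Big[(y_i-\sqrt{\alpha_*})^2+c\rho_i^2\langle z_i-1\rangle\Big]+ch^3\,\mathbf 1[B\text{ is a bad block}].$$

*Proof.* By (5.3) and (5.4), a bad block has $\mu>h/4$ for either choice of $n$. So the last term follows provided we keep half of the term $ch\mu^2$ in (5.2).

*Blocks with $h<\ell\le3h$.* Here $(y_i-\sqrt{\alpha_*})^2=\gamma^2(z_i-1)^2$. Apply (5.2) with $n=h+1$.

*Blocks with $\ell\le h$.* Apply (5.2) with $n=h$; its first term is nonnegative. Let $a_k=\theta_h(P_k)$, $\xi_k=a_k-a_{k-1}-1$ and $\|\xi\|^2=\sum_k\xi_k^2$. By (5.3) and the Cauchy–Schwarz inequality,

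$$\min\big(|a_k-(k-\tfrac h2)|,\,h\big)\le\mu+\sqrt h\,\|\xi\|.$$

Since $z_i(x_k)=\Xi(a_k)-\Xi(a_{k-1})$, (5.4) gives

$$|z_i(x_k)-z_k^*|\le q|\xi_k|+Cm^2\big(\mu+\sqrt h\,\|\xi\|\big).$$

We have $\gamma^2q^2\le\alpha_h-\Gamma$ and $\gamma m\le1$. Hence

$$\sum_B(y_i-\sqrt{\alpha_*})^2=\gamma^2\sum_k\big(z_i(x_k)-z_k^*\big)^2\le(\alpha_h-\Gamma)\|\xi\|^2+C_1\big(h\|\xi\|^2+\mu^2\big),$$

with $C_1$ independent of $K$. Fix $K=\max(1,C_1)$. The right side is then at most $\alpha_h\|\xi\|^2+C_1\mu^2$, which (5.2) absorbs for large $h$. By (5.4) we also have $\langle z_i(x_k)-1\rangle\le4\xi_k^2$ and $\rho_i(x_k)\le q\max(|a_k|,|a_{k-1}|)$. This gives the remaining term.

*Rings, and blocks with $\ell>3h$.* Apply (5.2) with $n=h+1$. Put

$$\Gamma'=2(\alpha-\gamma\sqrt{\alpha_*})=\Gamma-(\alpha_*-\alpha)+(\sqrt{\alpha_*}-\gamma)^2.$$

Then $\Gamma'\ge0$ and $\Gamma\le\Gamma'+\alpha_*-\alpha\le\Gamma+C$. Consider the pointwise difference

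$$\alpha(z_i-1)^2+\alpha_*-\alpha-(y_i-\sqrt{\alpha_*})^2.$$

On rings, and beyond the first $3h$ sites of a block, it equals $\Gamma z_i^2-\Gamma'z_i$. This settles rings, where $\sum z_i=0$.

On the first $3h$ sites of a block it equals

$$\Gamma(z_i-1)^2+\alpha_*-\alpha\ \ge\ \Gamma-\frac{\Gamma'^2}{4\Gamma}-\Gamma'z_i\ \ge\ \frac\Gamma2-\Gamma'z_i.$$

Sum over the block, use $\sum z_i\le n+\mu$, and include the remaining term $-n(\alpha_*-\alpha)$ of (5.2). The result is at least

$$\tfrac32h\Gamma-(h+1)(\Gamma+C)-\Gamma'\mu\ \ge\ \tfrac14h\Gamma-Ch-\tfrac c2h\mu^2\ \ge\ -\tfrac c2h\mu^2.\qquad∎$$

### 5.3 Recombining the directions

Insert Lemma 7 into (5.1) and apply (1.1) with $a=\sqrt{\alpha_*}$. This produces the square $(\sum_iy_i-\sqrt{\alpha_*})^2$ at each site, minus

$$\sum_x\sum_{i\ne j}y_iy_j=\gamma^2\sum_x\sum_{i\ne j}z_iz_j+\mathrm{Err},\qquad\mathrm{Err}:=\sum_x\sum_{i\ne j}\big(2\gamma\psi_iz_j+\psi_i\psi_j\big).$$

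Since $\sigma^2=1$, two summations by parts give

$$\sum_xz_iz_j=\langle\nabla_j\vartheta_i,\nabla_i\vartheta_j\rangle\le\tfrac12\|\nabla_j\vartheta_i\|^2+\tfrac12\|\nabla_i\vartheta_j\|^2.$$

Write $\beta=\beta_{h+1}$ and $\kappa=\kappa_{h+1}$, so that $\nabla_iv=\beta\sinh m\vartheta_i$. From $|\sinh u-\sinh u'|\ge|u-u'|\cosh\frac{u+u'}2$ we get, pointwise,

$$M^{-2}(\nabla_j\nabla_iv)^2\ge\kappa m^2(\nabla_j\vartheta_i)^2+\tfrac14\kappa m^4\big(\nabla_j(\vartheta_i^2)\big)^2.$$

Multiply this by $\gamma^2/(\kappa m^2)$. We have $\kappa m^2=\alpha m/\sinh m\ge\alpha-\frac16$ and $\beta m\le1$. So the unused coefficient of $(\nabla_j\nabla_iv)^2$ is

$$M^{-2}\Big(1-\frac{\gamma^2}{\kappa m^2}\Big)=\frac{\kappa m^2-\gamma^2}{\beta^2m^2}\ge\frac h2.$$

It follows that

$$2M^{-2}\mathcal D-\gamma^2\sum_x\sum_{i\ne j}z_iz_j\ \ge\ h\mathcal D+c\sum_{i\ne j}\|\nabla_j(\vartheta_i^2)\|^2.$$

We collect the positive terms in one density. Put $f_i=\rho_i^2/h^2$ and

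$$s(x)=\Big\langle\sum_iz_i-1\Big\rangle+\sum_if_i\langle z_i-1\rangle+h^2\sum_{i\ne j}|\nabla_jf_i|^2+h\,\mathbf 1[x\text{ is an end site of a bad block}].$$

Let $S=\sum_xs(x)$. By (5.5), $\sum_iy_i-\sqrt{\alpha_*}=\gamma\big(\sum_iz_i-1+O(1/h)\big)$, and $\gamma\ge ch$. Also $h^4\|\nabla_jf_i\|^2\le2\|\nabla_j(\vartheta_i^2)\|^2$. We have therefore proved

$$X[G]\ge ch^2S+h\mathcal D-\mathrm{Err}. \tag{5.6}$$

It remains to bound $N$ and $\mathrm{Err}$ in terms of $S$.

### 5.4 Two directions are rarely active together

For $0<\delta\le1/4$, let $\vartheta_i^\flat$ be $\vartheta_i$ truncated to $[-\delta h,\delta h]$. Define $z_i^\flat$ from $\vartheta_i^\flat$ in the same way as $z_i$ from $\vartheta_i$, and put $z_i^\sharp=z_i-z_i^\flat$.

The number $z_i^\sharp$ lies between $0$ and $z_i$, and it vanishes if $\rho_i\le\delta h$. If $\rho_i>\delta h$ and $|z_i-1|>1/4$, then $1+|z_i|\le C_\delta s$. If $\rho_i\ge2\delta h$ and $|z_i-1|\le1/4$, then $z_i^\sharp=z_i$, provided $\delta h\ge2$. Hence

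$$\tfrac34\mathbf 1[\rho_i\ge2\delta h]-C_\delta s\le z_i^\sharp,\qquad|z_i^\sharp|\le2+C_\delta s. \tag{5.7}$$

Sum $z_i^\flat$ by parts over a segment $I$ in direction $i$. The two boundary terms are each at least $-\delta h$. Each interior broken bond contributes twice the truncation of $\theta(P_\ell)$ for the block ending there. This contribution is nonnegative if that block is good, and at least $-s(x_\ell)$ if it is bad. Together with (5.7), this gives

$$\sum_Iz_i\ge\tfrac34\,\#\{x\in I:\rho_i\ge2\delta h\}-2\delta h-C_\delta\sum_Is. \tag{5.8}$$

Say that direction $i$ is *$\eta$-active* at $x$ if $\rho_i(x+ke_i)\ge\eta h$ for some $|k|\le3h$. Let $Z_\eta$ be the set of sites with at least two $\eta$-active directions.

**Lemma 8.** *For $0<\eta\le1/4$ and $h$ large depending on $\eta$, we have $|Z_\eta|\le C_\eta S$.*

*Proof.* For a nonempty set $A\subset\{1,\dots,d\}$, let $s_A(x)$ be $h^{-|A|}$ times the sum of $s$ over the $|A|$-dimensional cube $x+[-4h,4h]^A$. Then $\sum_xs_A(x)\le CS$. It therefore suffices to find $\varepsilon=\varepsilon(\eta)>0$ such that $\max_As_A>\varepsilon$ on $Z_\eta$.

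Suppose instead that directions $1$ and $2$ are active at $0$ and that $s_A(0)\le\varepsilon$ for all $A$. Let $r=\lfloor\eta h/8\rfloor$.

We always have $\rho_1(y+e_1)\ge\rho_1(y)-|z_1(y)|$. As long as $\rho_1\ge\eta h/2$, we have $|z_1|\le2+16\eta^{-2}s$. So for $\varepsilon\le\eta^3/64$ there is an interval $I_1\subset[-4h,4h]$ of $r$ sites on the first axis on which $f_1\ge\eta^2/4$. Choose $I_2$ on the second axis in the same way, and put

$$\mathcal R=I_1\times I_2\times[0,r)^{d-2}.$$

Join $y_1e_1$ to $y\in\mathcal R$ by changing the coordinates $2,\dots,d$ in order. The leg in direction $j$ lies in $[-4h,4h]^{\{1,\dots,j\}}$. Each site of that cube is used in this leg by at most $r^{d-j+1}$ points $y$. By the Cauchy–Schwarz inequality and $h^2|\nabla_jf_1|^2\le s$,

$$\sum_{y\in\mathcal R}|f_1(y)-f_1(y_1e_1)|^2\le\frac Ch\sum_{j=2}^dr^{d-j+1}\varepsilon h^j\le C\varepsilon h^d.$$

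The same argument applies to $f_2$. Thus $\rho_1,\rho_2\ge\eta h/4$ on all but $C_\eta\varepsilon h^d$ sites of $\mathcal R$.

Take $\delta=\eta/(200d)$ and sum (5.8) over all lines of $\mathcal R$ in all directions:

$$\sum_{\mathcal R}\sum_iz_i\ge\tfrac32r^d-2d\,\delta h\,r^{d-1}-C_\eta\varepsilon h^d\ge\tfrac{11}8r^d-C_\eta\varepsilon h^d.$$

On the other hand, $\sum_iz_i\le\frac54+4s$ pointwise, so the left side is at most $\frac54r^d+4\varepsilon h^d$. For small $\varepsilon$ this is a contradiction. ∎

**Lemma 9.** $hN\le CS$.

*Proof.* A corner in an $(i,j)$-plane contains a site $x$ incident to broken bonds in both directions. So $x$ is an end of an $i$-block $B$ and of a $j$-block $B'$. We claim that

$$\sum_B\big(s+\mathbf 1_{Z_{1/8}}\big)\ge ch.$$

If either block is bad, then $s(x)\ge h$. So assume both are good, which gives $f_i(x),f_j(x)\ge1/16$. We may also assume $\sum_Bs\le\varepsilon h$ for a small constant $\varepsilon$.

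With $\delta=1/8$, goodness gives $\sum_Bz_i^\sharp\ge h/4$. Hence $|B|\ge h/10$ by (5.7). For the $\lfloor h/10\rfloor$ sites $y\in B$ nearest to $x$,

$$|f_j(y)-f_j(x)|^2\le h\sum_B|\nabla_if_j|^2\le\varepsilon.$$

So $f_j(y)\ge1/64$, and both $i$ and $j$ are $\frac18$-active at these sites. This proves the claim.

Each block is used by boundedly many corners, and each site lies in at most $d$ blocks. Summing and using Lemma 8 gives $hN\le C(S+|Z_{1/8}|)\le CS$. ∎

### 5.5 The error term

Split $z_j=z_j^\flat+z_j^\sharp$ in $\mathrm{Err}$, with $\delta$ to be chosen. By (5.5), $\gamma|\psi_i|\le Ch$ and $|\psi_i|\le C$.

*The truncated part.* Summation by parts gives $\sum_x\psi_iz_j^\flat=\sum_x\vartheta_j^\flat\,\nabla_j(\sigma\psi_i)$. The value $\psi_i(x)$ is determined by the spins on $x+[-3h,3h]e_i$, and it vanishes if these are all equal.

If there is no corner between this segment and its translate by $e_j$, then $\nabla_i\sigma$ agrees on the two segments. The segments are then identical or both constant, so $\nabla_j(\sigma\psi_i)(x)=0$. Thus at most $6hN$ sites contribute. By Lemma 9,

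$$\gamma\Big|\sum_x\psi_iz_j^\flat\Big|\le C\delta h^3N\le C\delta h^2S.$$

*The remaining terms.* If $\psi_i(x)\ne0$ and the $i$-block through $x$ is good, then $i$ is $\delta$-active at $x$. If $z_j^\sharp(x)\ne0$, then $j$ is $\delta$-active at $x$. So $2\gamma\psi_iz_j^\sharp+\psi_i\psi_j$ is supported on $Z_\delta$ together with the first $3h$ sites of the bad blocks.

By Lemma 8 and the definition of $s$, this set has at most $C_\delta S$ sites. By (5.7), each term is at most $Ch(1+C_\delta s)$ in absolute value. Altogether,

$$|\mathrm{Err}|\le(C\delta+C_\delta/h)\,h^2S.$$

Choose $\delta$ small and then $h$ large. Now (5.6) and Lemma 9 give

$$X[G]\ge ch^2S+h\mathcal D\ge ch^3N+h\mathcal D.$$

This proves Proposition 6. ∎

## 6. Proof of Theorem 2

We first pass from the lattice resolvent to the Euclidean kernel.

**Lemma 10.** *For $0<m\le1$, the function $f=\hat Y_m-\frac{\sinh m}m(\lambda+M^2)^{-1}$ satisfies*

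$$|\Pi f|\le C\sum_{i<j}\frac{\lambda_i\lambda_j}{(\lambda+M^2)^2}.$$

*Proof.* Call a function on $[-\pi,\pi]^d$ *tame* if it is even in each variable and bounded in $C^4$ uniformly in $m$. For tame $u$, telescoping writes $\Pi u$ as a sum of mixed differences in two variables $k_i,k_j$, both based at $0$. By evenness,

$$|\Pi u|\le C\sum_{i<j}k_i^2k_j^2. \tag{6.1}$$

By (2.1), $\hat Y_m-(|k|^2+m^2)^{-1}$ is a constant plus a tame function.

The function $\Phi(y)=2-2\cos\sqrt y$ is entire. It satisfies $\Phi(-m^2)=-M^2$, $\Phi'(-m^2)=\sinh m/m$, and $\Phi'\ge c$ on $[-1,1]$. The poles therefore cancel in

$$\frac1{y+m^2}-\frac{\sinh m/m}{\Phi(y)+M^2},$$

which is smooth on $0\le y\le1$ uniformly in $m$. Let $\chi$ be a smooth radial cutoff, supported in $|k|\le1$ and equal to $1$ near $0$. Then

$$f=\text{constant}+\text{tame}+\chi\,\frac{\sinh m}m\Big[\frac1{\Phi(|k|^2)+M^2}-\frac1{\lambda+M^2}\Big].$$

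The last term vanishes on the axes, so $\Pi$ leaves it unchanged. Moreover $\Phi(|k|^2)-\lambda=\Pi\big[\Phi(|k|^2)\big]$ obeys (6.1). The lemma follows because $\lambda_i$ is comparable to $k_i^2$, and $\Phi(|k|^2)$ is comparable to $\lambda$ for $|k|\le1$. ∎

Let $mh\le K_0$. The definitions of $\Pi$ and $U_m$, together with (2.3), give

$$X[Q_m]=\frac{\sinh m}mX[G]+\sum_{\nu\ne0}X[U_{m_\nu}]+V',$$

where $V'$ is the form with symbol $\Pi f$. By Lemma 10 and Plancherel's theorem, $|V'|\le C\mathcal D$. By (4.2), the negative parts of the terms with $\nu\ne0$ add up to at most $CN$. For large $h$, Proposition 6 absorbs both errors:

$$X[Q_m]\ge N+\max(0,X[U_{m'}]).$$

Combining this with Proposition 5, we obtain, for $h\ge h_0(d)$ and every $m>0$,

$$X[Q_m]\ge c(m)N+\max(0,X[U_{m'}]).$$

Here $c(m)>0$ is bounded below on bounded sets of $m$. Since $m'\ge2\pi$, Lemma 4 gives $X[U_{m'}]\ge c'\mathcal N-C'N$, with constants that are uniform for bounded $m$. The two inequalities imply $X[Q_m]\ge c\mathcal N$. This proves Theorem 2, and with it Theorem 1. ∎
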